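\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\spr}{\mathrm{sp}}
\newcommand{\dft}{\mathrm{def}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rt}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Servers to Spare:\\ Tight Bounds for the $(h,k)$-Server Problem on HSTs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the randomized competitive ratio of the $(h,k)$-server problem on HSTs is
$\Theta\big(\sqrt{\log(2h)\cdot\log\frac{2k}{k-h+1}}\big)$ for all $k\ge h\ge 1$.
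For $k\ge 2h$ this is $\Theta(\sqrt{\log h})$, where the previous bounds were $O(\log h)$ and $\Omega(\log\log h)$.
\end{abstract}

\section{Introduction}

In the $(h,k)$-server problem, an online algorithm controls $k$ servers in a metric space. Requests $r_1,r_2,\ldots$ arrive one by one, and a server must be brought to each of them. The algorithm pays the distance traveled, and is compared with the cost $\OPT$ of the best offline solution that has only $h\le k$ servers. It is $\rho$-competitive if on every fixed request sequence its expected cost is at most $\rho\cdot\OPT$ plus a constant independent of the sequence. The case $h=k$ is the $k$-server problem of Manasse et al.~\cite{MMS}. We measure the surplus of servers by
\[ L:=\ln\frac{2k}{k-h+1}\ \in\ [\ln 2,\ \ln 2h], \]
so that $L=\Theta(\log(1/\eps))$ when $k=(1+\eps)h$ and $1/h\le\eps\le 1/2$. For paging, the randomized competitive ratio is $\Theta(L)$~\cite{Young}.

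Hierarchically separated trees (HSTs) are the usual route from paging to general metrics. Bubeck et al.~\cite{BCLLM} gave an $O(\log^2k)$-competitive $k$-server algorithm on HSTs. Buchbinder, Gupta, Molinaro and Naor~\cite{BGMN} obtained the same ratio by Bregman projections, and proved the bound $O(\min\{D,\log k\}\cdot L)$ for the $(h,k)$-server problem on HSTs of depth $D$. A recent preprint of OpenAI~\cite{OAI} proves an $O(\log^2k)$ bound on all metrics. Its tree allocation theorem gives $O(\log k)$ on HSTs, and hence $O(\log h)$ for the $(h,k)$-server problem. On deep trees, none of these bounds beats $O(\log h)$, however many extra servers there are. In the other direction, Bienkowski et al.~\cite{BBCJ} proved a lower bound of $\Omega(\log\log h)$ on trees for arbitrarily large $k$, and pointed out the exponential gap to $\log h$.

We close this gap on HSTs. The answer is the geometric mean of $L$ and $\log h$.

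\begin{theorem}[HSTs]\label{thm:upper}
For all $k\ge h\ge1$ and every finite HST, there is an $O(\sqrt{L\log(2h)})$-competitive randomized algorithm for the $(h,k)$-server problem.
\end{theorem}

\begin{theorem}[Lower Bound]\label{thm:lower}
For all $k\ge h\ge1$ there is a finite HST on which every randomized algorithm for the $(h,k)$-server problem has competitive ratio $\Omega(\sqrt{L\log(2h)})$.
\end{theorem}

Thus the product $\log k\cdot\log(1/\eps)$ in~\cite{BGMN} can be replaced by its square root, and by nothing asymptotically smaller. When $L=\Omega(\log h)$, and in particular when $h=k$, the two theorems recover the known ratio $\Theta(\log h)$. Whenever $L=o(\log h)$, both are new. Theorem~\ref{thm:lower} also raises the lower bound of~\cite{BBCJ} for general metrics to $\Omega(\sqrt{\log h})$. The embedding of~\cite{FRT} gives the following.

\begin{corollary}
On every $n$-point metric, the $(h,k)$-server problem has a randomized algorithm with competitive ratio $O(\log n\cdot\sqrt{L\log(2h)})$.
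\end{corollary}

A different choice of parameters improves the $O(DL)$ bound of~\cite{BGMN} for HSTs.

\begin{theorem}[Low-Depth HSTs]\label{thm:depth}
On HSTs of depth $D$ there is a randomized algorithm with competitive ratio $O(\sqrt{DL}+L\log(D+1))$.
\end{theorem}

Our algorithms come from a minimax argument. Unlike those of~\cite{BCLLM,BGMN}, they are not explicit, and we make no claim about running time. We also do not determine the ratio on general metrics.

\medskip\noindent\textbf{Techniques.}
We use the framework of~\cite{OAI}. Fix a distribution on request sequences, and view the number $N_v$ of optimal servers under a node $v$ as a hidden random variable. Each node has a \emph{target}, a superadditive function of the posterior law of $N_v$, and must be allocated at least that much server mass. Targets fluctuate as information arrives. To move slowly, a child needs some slack around its target. Relaxing the targets slightly on each edge into a light child provides relative slack $\eta\approx1/\log h$, and leads to the ratio $O(\log h)$.

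Our improvement comes from targets that are \emph{strictly} superadditive unless the children's counts are proportional to their parent's. If they are proportional, each child can take a fixed fraction of its parent's allocation, and needs no slack. If a child deviates from proportionality by a relative amount $z$, strictness gives it extra slack of order $z^2/L$. Following a martingale within a window of width $\pi(z)$ costs $\int dz/\pi(z)$ times the optimal movement. The ratio is therefore governed by
\[ \int\frac{dz}{\eta+z^2/L}=\Theta\big(\sqrt{L/\eta}\big). \]
The main work is to find the center of this window at only $O(1)$ times the optimal cost.

The lower bound exploits the same trade-off. Requests choose between the two children of a binary tree node at random. The online algorithm gains nothing by moving, whereas the offline solution shifts a small fraction of its servers toward the child that is about to be busier. These small gains add up over $\Theta(\log h)$ levels.

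\paragraph{Roadmap.}
In \S\ref{sec:dist} we pass to a known distribution and, as a warm-up, show how to track a single ratio. We prove Theorems~\ref{thm:upper} and~\ref{thm:depth} in \S\ref{sec:upper}, and Theorem~\ref{thm:lower} in \S\ref{sec:lower}. The proofs of three lemmas about the targets appear in Appendix~\ref{sec:app}.

\subsection{Related Work}

Sleator and Tarjan~\cite{ST} introduced resource augmentation for paging. Bansal et al.~\cite{BEJK} gave deterministic $(h,k)$-server algorithms for trees of bounded depth, and Coester et al.~\cite{CKL} related the regime $k\to\infty$ to the infinite server problem. For $h=k$ on general metrics, the bound of~\cite{OAI} matches the $\Omega(\log^2k)$ lower bound of Bubeck, Coester and Rabani~\cite{BCR}. Coester and Cosson~\cite{CC} showed how to achieve the guarantees of~\cite{BCLLM,BGMN} on HSTs in polynomial time.

Several ingredients of our upper bound are from~\cite{OAI}: the posterior of a hidden optimum combined with minimax, superadditive targets with size-dependent slack, giving a dominant child the remainder, affine potentials, and the separation of coarse from fine estimates. We prove what we need of these. Parking mass at internal nodes and the use of $k+\frac12$ servers are from~\cite{BCLLM}. Our targets are two-parameter relatives of the optimized certainty equivalents of Ben-Tal and Teboulle~\cite{BT}. A recursion on groups of servers, finished by requesting fresh copies of a tree, is also the outline of the lower bound in~\cite{BBCJ}, which uses paging at each level.

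\subsection{Notation and Preliminaries}

An HST is a rooted tree whose leaves, all at the same level, are the points of the metric. The edges from a node $u$ to its children $\ch(u)$ have length $w_u$, and $w_v=w_u/\tau$ for each internal child $v$. The root is $\rt$. The depth $D$ is the largest number of branching nodes on a root-leaf path. For fixed $\tau>1$, every finite ultrametric is within a constant factor of such a tree, with no increase in depth. So we may take $\tau$ to be a large absolute constant.

An \emph{allocation} is a vector $(a_v)\ge0$ with $a_u\ge\sum_{v\in\ch(u)}a_v$ for all internal $u$. Changing it costs $\sum_uw_u\sum_{v\in\ch(u)}|\Delta a_v|$. We use the following rounding result.

\begin{theorem}[{\cite[Lemmas 3.3 and 3.4]{BCLLM}, \cite[\S5.2]{BBMN}}]\label{thm:round}
Let $\tau>5$. An online algorithm that maintains an allocation with $a_\rt=k+\frac12$, and with $a_{r_t}\ge1$ at each time $t$, can be converted into a randomized $k$-server algorithm. The expected cost grows by at most an absolute constant factor and an additive constant.
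\end{theorem}

We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$ (independent of $\tau$), and $A\approx B$ if also $B\lesssim A$. For $a\ge0$ and $b>0$ let $\KL(a,b):=a\ln(a/b)-a+b$. This function is jointly convex, and it satisfies
\begin{gather}
(\sqrt a-\sqrt b)^2\le\KL(a,b)\le\frac{(a-b)^2}{b},\qquad
\KL(a,b)\ge\frac{|a-b|}2\ln\Big(1+\frac{|a-b|}b\Big),\label{eq:kl1}\\
|a-b|\le\KL(a,b)+2\sqrt{b\,\KL(a,b)}.\label{eq:kl2}
\end{gather}

\section{Playing Against a Known Distribution}\label{sec:dist}

Set
\[ \delta:=\frac{k-h+1/2}{20(k+1/2)},\qquad \lambda:=1+\ln(2/\delta)\approx L. \]
The next theorem is proved in \S\ref{sec:upper}.

\begin{theorem}[Main Theorem: Known Distribution]\label{thm:dist}
For every distribution on request sequences of a given length, there is an online algorithm that maintains an allocation with $a_\rt=h$ and $a_{r_t}\ge1-10\delta$, at expected cost at most $O(R)\cdot\E[\OPT]+C'$. Here $R$ is either of the ratios in Theorems~\ref{thm:upper} and~\ref{thm:depth}, and $C'$ depends only on the tree, $h$ and $k$.
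\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:upper} and~\ref{thm:depth}]
Divide the allocation by $1-10\delta\ge\max\{\frac12,\frac h{k+1/2}\}$, and raise $a_\rt$ to $k+\frac12$. For a fixed length, the online algorithms that meet the requirements of Theorem~\ref{thm:round} form a compact convex set. On each sequence their cost is convex and continuous. By the minimax theorem, one of them has cost at most $O(R)\cdot\OPT+O(C')$ on every sequence of that length. It satisfies the same bound on shorter sequences, since repeating the last request does not change $\OPT$. There are countably many prefixes, so a subsequence of these algorithms converges on all prefixes as the length grows. Apply Theorem~\ref{thm:round} to the limit.
\end{proof}

\subsection{Potentials}

Fix the distribution, and an optimal solution for each sequence. Let $\F_t$ be generated by $r_1,\dots,r_t$. Let $N_v(t)$ be the number of optimal servers under $v$ at time $t$; it may depend on future requests. Write $\Delta X=X_t-X_{t-1}$, and put
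\[ \mu_v(t):=\E\big[\,|\Delta N_v|\ \big|\ \F_{t-1}\big],\qquad m_v:=\E\sum_t\mu_v(t). \]
Then $\E[\OPT]=\sum_uw_u\sum_{v\in\ch(u)}m_v$. For an adapted process $X$, define
\[ \partial_tX:=\E[\Delta X\mid\F_{t-1}],\qquad \|X\|:=\E\sum_t|\partial_tX|,\qquad \TV(X):=\E\sum_t|\Delta X|\ \ge\|X\|. \]
A process is \emph{bounded} if it has a bound depending only on the tree, $h$ and $k$. In inequalities between totals over time we omit additive terms of this kind.

Each of our estimates is a \emph{state} $\theta_t$ with a potential $\Psi_t(\theta)$. In each step we first reveal the request with the state frozen, and then update the state.

\begin{lemma}[Accounting]\label{lem:acct}
Suppose that $\Psi_t(\theta_t)$ is adapted and bounded, and that $f_t,d_t,i_t\ge0$ satisfy
\[ \E[\Psi_t(\theta_{t-1})-\Psi_{t-1}(\theta_{t-1})\mid\F_{t-1}]\le f_t,\qquad \Psi_t(\theta_t)\le\Psi_t(\theta_{t-1})-d_t+i_t. \]
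Then the total drop $\E\sum_td_t$ and the quantity $\|\Psi(\theta)\|$ are both $\lesssim\E\sum_t(f_t+i_t)$.
\end{lemma}
\begin{proof}
Telescoping bounds the total drop. The positive part of $\partial_t\Psi(\theta)$ is at most $f_t+\E[i_t\mid\F_{t-1}]$. The expected totals of the positive and negative parts differ by a bounded amount.
\end{proof}

We call $f_t$ the \emph{frozen drift} and $i_t$ the \emph{increase}.

\subsection{Warm-up: Tracking a Ratio}

Suppose we want to keep an estimate $\hat z$ within $\vartheta\pi(\hat z)$ of a ratio $z=X/W$. Here $W>0$, the ratio stays in an interval $Z\ni0$, and the \emph{window} $\pi$ is a positive Lipschitz function on $Z$. Assume $\vartheta\cdot\mathrm{Lip}(\pi)\le\frac12$. Define $\Lambda$ by $\Lambda(0)=\Lambda'(0)=0$ and $\Lambda''=1/\pi$, and let
\begin{equation}\label{eq:psi}
\Psi(\hat z):=-\Lambda'(\hat z)\,X+\big(\hat z\Lambda'(\hat z)-\Lambda(\hat z)\big)\,W .
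\end{equation}

\begin{lemma}\label{lem:ratio}
Let $R\ge\int_Zdz/\pi(z)$. In~\eqref{eq:psi}, the coefficient of $X$ lies in $[-R,R]$ and that of $W$ lies in $[0,R|\hat z|]$. Moreover $\Psi(z)\le0$, and if $|z-\hat z|>\vartheta\pi(\hat z)$ then $\Psi(\hat z)-\Psi(z)\ge\frac\vartheta5W|z-\hat z|$.
\end{lemma}
\begin{proof}
The bounds on the coefficients follow from $|\Lambda'|\le R$ and convexity. We have $\Psi(z)=-W\Lambda(z)\le0$ and $\Psi(\hat z)-\Psi(z)=W\int_{\hat z}^z\frac{z-r}{\pi(r)}dr$. On the first $\vartheta\pi(\hat z)/2$ units of this interval, $\pi(r)\le\frac54\pi(\hat z)$ and $|z-r|\ge|z-\hat z|/2$.
\end{proof}

So if we set $\hat z\gets z$ whenever $z$ leaves the window, the potential pays for the move. Since $\Psi$ is linear in $(X,W)$, its frozen drift depends only on $\partial_tX$ and $\partial_tW$. Martingale fluctuations are free.

\section{The $(h,k)$-Server Problem on HSTs}\label{sec:upper}

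\subsection{Plans and Targets}

Let $N\ge0$ be a random variable on a finite probability space. A \emph{plan} for $N$ is a tuple $\xi=(b,s,y,x)$, where $b,s$ are numbers and $y,x$ are random variables, such that
\[ s\ge\delta b\ge0,\qquad y\ge0,\qquad 0\le x\le b,\qquad b+y-x\le N. \]
Think of $b$ as a guess for $N$, of $y$ and $x$ as the excess and the shortfall, and of $s$ as a scale. We always write $n:=b+s$, $p:=s+x$ and $q:=s+y$. For $\kappa\in[3,5]$, define
\[ f^\kappa(\xi):=b+(\sqrt{sq}-s)-\Gamma(s,n)-\Gamma(p,n),\qquad \Gamma(p,n):=p\Big(\kappa+\frac1\lambda\ln\frac pn\Big), \]
with $\Gamma(0,0)=0$. The \emph{value} of the plan is $\val^\kappa(\xi):=\E f^\kappa(\xi)$, and the \emph{target} is
\[ T^\kappa(N):=\max_\xi\val^\kappa(\xi). \]
(The maximum is attained, by~\eqref{eq:b} below.) The entropy terms in $\Gamma$ make the target strictly superadditive. The square root makes it insensitive to rare large values of $N$.

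Since $\delta n/2\le s\le p\le n$, on the relevant range we have
\begin{equation}\label{eq:gamma}
2p\le\Gamma(p,n)\le5p,\qquad 2\le\partial\Gamma/\partial p\le6,\qquad -1\le\partial\Gamma/\partial n\le0.
\end{equation}
The slope of $f^\kappa$ in $y$ lies in $[0,\frac12]$. Hence for given $(b,s)$ the best choice is $y=(N-b)^+$ and $x=(b-N)^+$. Let $g^\kappa(b,s;N)$ be the resulting value of $f^\kappa$. As a function of $N$ it is nondecreasing, $6$-Lipschitz, and at most $N$.

It follows that $T^\kappa(N)$ depends only on the law of $N$, is nondecreasing in $N$ and nonincreasing in $\kappa$, and lies in $[0,\E N]$. It is homogeneous and superadditive in $N$, because plans can be scaled and added, and $f^\kappa$ is homogeneous and concave. The plan $(1,\delta,0,0)$ shows that
\begin{equation}\label{eq:one}
N\ge1\quad\Longrightarrow\quad T^\kappa(N)\ge1-10\delta\ge\tfrac12 .
\end{equation}

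\subsection{Properties of the Targets}

The proofs of the three lemmas in this subsection are in Appendix~\ref{sec:app}. For a random variable $y\ge0$, let $U(y):=(\E\sqrt y)^2$. Define the \emph{spread} of $N$, and the spread and \emph{deficit} of a plan, by
\begin{gather*}
S(N):=\min_{z\ge0}\big\{\delta z+\E(z-N)^++U((N-z)^+)\big\},\\
\spr(\xi):=\E p,\qquad \dft(\xi):=T^\kappa(N)-\val^\kappa(\xi).
\end{gather*}

\begin{lemma}[Spread]\label{lem:spread}
Let $\kappa\in[3,5]$.
\begin{enumerate}
\item[(i)] Every plan satisfies $\spr(\xi)\lesssim S(N)+\dft(\xi)$, $\ S(N)\lesssim\spr(\xi)+\dft(\xi)$, and $U(y)\lesssim s+\dft(\xi)$.
\item[(ii)] $\delta T^\kappa(N)\lesssim S(N)\lesssim T^\kappa(N)\approx T^3(N)$, and an optimal plan has $n\approx T^\kappa(N)$.
\item[(iii)] If $\kappa\ge4$, then $T^3(N)-T^\kappa(N)\approx S(N)$.
\item[(iv)] If $N'\le N$ and $d=T^\kappa(N)-T^\kappa(N')$, then $S(N')\lesssim S(N)+d$ and $S(N)\lesssim S(N')+d$.
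\end{enumerate}
\end{lemma}

The next lemma says that when superadditivity is nearly tight, the parts are nearly proportional to the whole.

\begin{lemma}[Gap]\label{lem:gap}
Let $N\ge\sum_vN_v$ and $4\le\kappa\le\kappa_v\le5$. Put $T=T^\kappa(N)$, $T_v=T^{\kappa_v}(N_v)$ and $G=T-\sum_vT_v\ge0$, and assume that all $T_v>0$. Define the \emph{misfit} of a multiplier $\sigma\ge0$ by
\begin{equation}\label{eq:misfit}
M_v(\sigma):=T_v+\sigma T-2\,T^{\kappa_v}\big(\min\{N_v,\sigma N\}\big).
\end{equation}
Then $\sum_v(\kappa_v-\kappa)S(N_v)\lesssim G$. Suppose also that $G\le c\sum_vS(N_v)$ for a small enough absolute constant $c$, and that the numbers $H_v,V_v$ satisfy
\[ H_v\approx S(N_v),\qquad V_v\approx S(N)\,T_v/T,\qquad |H_v-V_v|\lesssim\min_\sigma M_v(\sigma). \]
Then $\sum_v\KL(H_v,V_v)\lesssim\lambda G$.
\end{lemma}

From now on, targets and spreads at time $t$ are computed from the conditional law given $\F_t$. For any hidden process $N$ and any fixed $\kappa$,
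\begin{equation}\label{eq:drift}
\partial_t\,T^\kappa(N)\ge-6\,\E\big[\,|\Delta N|\ \big|\ \F_{t-1}\big].
\end{equation}
Indeed, use at time $t$ the pair $(b,s)$ that was optimal at time $t-1$, and apply the tower property and the Lipschitz bound on $g^\kappa$.

\begin{lemma}[Baselines]\label{lem:base}
For each node $v$ there is an adapted process $B_v$ with $\TV(B_v)\lesssim m_v$ and $0\le B_v-T^3(N_v)\lesssim S(N_v)$. The process $B_\rt$ is constant.
\end{lemma}

By Lemma~\ref{lem:spread}, $B_v-T^\kappa(N_v)\approx S(N_v)$ and $B_v\approx T^\kappa(N_v)$ for all $\kappa\in[4,5]$.

\subsection{Sizes and Resets}

The \emph{size} $\nu_v$ starts at $B_v$, and is set to $B_v$ whenever $B_v\notin[\nu_v/2,2\nu_v]$. Thus $\nu_v\approx T^3(N_v)$ and $\TV(\nu_v)\lesssim m_v$. We count a node among its own ancestors. A node is \emph{active} if all its ancestors have size at least $\frac14$. By~\eqref{eq:one}, the root and the requested leaf are active. The child of largest size is \emph{heavy}, with ties broken in a fixed order. Any other active child is \emph{light}.

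For a light child $v$ of $u$, put
\[ \hat c_v:=\nu_v/\nu_u,\qquad \ell_v:=1+(\ln(1/\hat c_v))^+,\qquad \eta_v:=\eta\,\ell_v,\qquad\text{where }\eta:=c_1/\ln(2h). \]
For a heavy child put $\eta_v:=0$. Set $\kappa_\rt:=4$, and $\kappa_v:=\kappa_u+\eta_v$ for each active child $v$ of $u$. Let $T_v:=T^{\kappa_v}(N_v)$ if $v$ is active, and $T_v:=0$ otherwise.

A light node $v$ has a sibling of at least its own size. So superadditivity gives $T^3(N_u)\ge(1+\Omega(1))T^3(N_v)$, and therefore $\ell_v\lesssim\ln(T^3(N_u)/T^3(N_v))$. Along a path of active nodes these logarithms sum to $O(\ln 2h)$. We choose the constant $c_1$ so that all $\kappa_v\le5$. Note that $\eta\lesssim1/\lambda$.

An \emph{event} occurs at a node when its size changes, or when it starts or stops being heavy. A node is \emph{reset} when an event occurs at one of its ancestors. Between resets of $v$, its status and the numbers $\hat c_v,\eta_v,\kappa_v$ are constant. Define
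\[ j_v(t):=(\nu_v(t-1)+\nu_v(t))\cdot\mathbf 1[v\text{ is reset at time }t],\qquad Q_u:=\sum_{v\in\{u\}\cup\ch(u)}\Big(m_v+\E\sum_tj_v(t)\Big). \]
The quantity $Q_u$ is the budget for all the work done at $u$.

\begin{lemma}[Resets]\label{lem:reset}
We have $\sum_uw_uQ_u\lesssim\E[\OPT]$, and $\|T_u\|+\sum_{v\in\ch(u)}\|T_v\|\lesssim Q_u$.
\end{lemma}
\begin{proof}
A size that changes does so by a factor of at least $2$, so its old and new values are at most $2|\Delta\nu_v|$. If the heavy child changes, then the old or the new heavy child has changed size. If the other one has not, its size is at most the old or the new size of the first. Hence the sum of $\nu_v(t-1)+\nu_v(t)$ over the children $v$ of $u$ that have an event is $\lesssim\sum_{v\in\ch(u)}|\Delta\nu_v|$. By superadditivity, the sizes on any one level below $v$ sum to $O(\nu_v)$. Since the weights decrease geometrically, all resets caused by these events have weighted total $\lesssim w_u\sum_{v\in\ch(u)}m_v$. This proves the first claim.

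For the second, apply Lemma~\ref{lem:acct} to $-T_v$, whose state is $\kappa_v$ together with the status of $v$. The frozen drift is at most $6\mu_v$ by~\eqref{eq:drift}, and the increase is $\lesssim j_v$.
\end{proof}

\subsection{Aligning the Baselines}

Fix an internal node $u$. Until \S\ref{sec:wrap}, $v$ ranges over its children. When $u$ is active, we use the notation of Lemma~\ref{lem:gap} for $N=N_u$, $\kappa=\kappa_u$ and the active children. In particular $G=T_u-\sum_vT_v$.

The baselines $B_v$ are chosen separately, so they need not be proportional to the targets even when the counts are. We now correct this, at a cost of only $O(Q_u)$.

\begin{lemma}[Aligned Baselines]\label{lem:align}
There are adapted processes $\beta_v$, equal to $0$ when $v$ is inactive, with $\sum_v\TV(\beta_v)\lesssim Q_u$. For active $v$, the numbers $H_v:=\beta_v-T_v$ and $V_v:=\beta_v(B_u-T_u)/B_u$ satisfy
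\[ H_v\approx S(N_v),\qquad |H_v-V_v|\lesssim\min_\sigma M_v(\sigma). \]
In particular, $\beta_v\approx T_v$ and $V_v\approx S(N_u)T_v/T_u$.
\end{lemma}

\begin{proof}
\emph{The multiplier.} The target in the last term of~\eqref{eq:misfit} is at most $\min\{T_v,\sigma T_u\}$. Therefore
\begin{equation}\label{eq:mlow}
M_v(\sigma)\ge|T_v-\sigma T_u|,\qquad M_v(0)=T_v.
\end{equation}
For inactive $v$ let $\sigma_v:=0$. For active $v$, move $\sigma_v$ to a minimizer of $M_v$ at time $0$, at each reset, and whenever $M_v(\sigma_v)>3\min_\sigma M_v(\sigma)$. By~\eqref{eq:mlow}, $\sigma_vT_u\le4T_v$, so $\sum_v\sigma_v\le4$. Write $M_v$ for $M_v(\sigma_v)$, which is $0$ for inactive $v$.

We use $M_v$ as a potential. Its state consists of $\sigma_v$ and the parameter $\kappa_v$ in the last term of~\eqref{eq:misfit}. By~\eqref{eq:drift}, the frozen drift is at most
\[ |\partial_tT_v|+\sigma_v|\partial_tT_u|+12(\mu_v+\sigma_v\mu_u). \]
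At a reset, the frozen value is at least $-2T^3(N_v)$ and the new value is at most $T_v$, so the increase is $\lesssim j_v$. At any other move, the drop is at least half the sum of the old and new values. By~\eqref{eq:mlow}, it is then at least $T_u|\Delta\sigma_v|/2$. Lemmas~\ref{lem:acct} and~\ref{lem:reset} give
\begin{equation}\label{eq:sigma}
\sum_v\|M_v\|\lesssim Q_u,\qquad \sum_v\E\sum_tB_u(t)\,|\Delta\sigma_v|\lesssim Q_u.
\end{equation}
The second bound includes the resets of $v$, for the following reason. We have $B_u(t)\sigma_v(t)\lesssim\nu_v(t)$. If $\nu_u$ is unchanged, then also $B_u(t)\sigma_v(t-1)\lesssim\nu_v(t-1)$. If $\nu_u$ changes, then $\sum_vB_u(t)\sigma_v(t-1)\lesssim j_u(t)$.

\emph{The mode.} Let $Y_v:=\sigma_v(B_u-T_u)$. By~\eqref{eq:sigma} and Lemmas~\ref{lem:base} and~\ref{lem:reset}, $\sum_v\|Y_v\|\lesssim Q_u$. For active $v$ we have $Y_v\approx S(\sigma_vN_u)$. Apply Lemma~\ref{lem:spread}(iv), with parameter $\kappa_v$, to compare $\min\{N_v,\sigma_vN_u\}$ with each of $N_v$ and $\sigma_vN_u$. Both differences of targets are at most $M_v$, so
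\begin{equation}\label{eq:stab}
S(N_v)\lesssim Y_v+M_v,\qquad Y_v\lesssim S(N_v)+M_v.
\end{equation}
Fix a constant $\eps\le\frac14$ so small that $M_v\le2\eps Y_v$ implies $S(N_v)\approx Y_v$. Each child is in \emph{near} or \emph{far} mode. It switches to far when $M_v>2\eps Y_v$, and to near when $M_v<\eps Y_v$; the initial mode respects these rules. For active $v$, define
\[ \beta_v:=\sigma_vB_u\quad\text{in near mode},\qquad \beta_v:=B_v\quad\text{in far mode}. \]
In near mode, $V_v=Y_v$ and $|H_v-V_v|=|\sigma_vT_u-T_v|\le M_v\le Y_v/2$, so $H_v\approx S(N_v)$. In far mode, $H_v\approx S(N_v)$ by Lemma~\ref{lem:base}, and $Y_v\lesssim M_v$. Then $H_v\lesssim M_v$ by~\eqref{eq:stab}, and $V_v\lesssim(T_v/T_u)(B_u-T_u)\lesssim Y_v+M_v\lesssim M_v$ by~\eqref{eq:mlow}. In both modes $|H_v-V_v|\lesssim M_v\le3\min_\sigma M_v(\sigma)$.

\emph{The movement.} Give the mode the potential $M_v-\frac32\eps Y_v$ when near, and its negative when far. The frozen drifts total $O(Q_u)$, and each switch gives a drop of $\Omega(M_v+Y_v)$. This pays for the jump in $\beta_v$, because
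\[ |\sigma_vB_u-B_v|\le Y_v+M_v+(B_v-T_v)\lesssim Y_v+M_v. \]
Apart from these jumps, $|\Delta\beta_v|\lesssim|\Delta B_v|+\sigma_v(t-1)|\Delta B_u|+B_u(t)|\Delta\sigma_v|+j_v(t)$. The total is $O(Q_u)$ by~\eqref{eq:sigma} and Lemma~\ref{lem:base}.
\end{proof}

\subsection{The Allocation Algorithm}

The children start from the amounts $\beta_v$, and child $v$ can afford to give up $H_v$. We split the amount that must be given up in proportions close to those of the $H_v$.

Fix a constant $K_0$ such that $B_u/K_0\le T_u/2$ whenever $u$ is active. Let $H_v:=0$ for inactive $v$, and define
\[ \beta:=\max\Big\{\sum_v\beta_v,\ \frac{B_u}{K_0}\Big\},\qquad W:=\beta-\sum_vT_v,\qquad c_v:=\frac{\beta_v}\beta,\qquad X_v:=H_v-c_vW, \]
with $c_v=0$ if $\beta=0$. Then $\sum_vH_v\le W\le\beta$. Also $W\gtrsim\delta\beta$, since $H_v\gtrsim\delta\beta_v$ by Lemma~\ref{lem:spread}(ii). If $u$ is active then $\beta\approx T_u$, so $c_v\approx\hat c_v$ for light $v$. For such $v$, let
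\[ z_v:=\frac{X_v}{\hat c_vW}\ \in\ Z_v:=\big[-K,\ K\min\{1/\delta,\ e^{\ell_v}\}\big]. \]
The inclusion holds for a large enough constant $K$, because $H_v\le\min\{W,\beta_v\}$. The window of $v$ is
\[ \pi_v(z):=\eta+\eta_vz^++\frac{|z|\ln(1+|z|)}\lambda . \]
On $Z_v$ we have $\ln(1+|z|)\lesssim\lambda$, so $\pi_v$ is $O(1)$-Lipschitz and $\pi_v(z)\lesssim1+|z|$.

\begin{lemma}[The Windows Fit]\label{lem:fit}
If $u$ is active, then $\sum_{v\text{ light}}\hat c_v\pi_v(z_v)\lesssim\min\{1,G/W\}$.
\end{lemma}
\begin{proof}
We have $\hat c_v\pi_v(z_v)\lesssim\hat c_v(1+|z_v|)\lesssim c_v+H_v/W$, and these terms sum to at most $2$. So we may assume that $G/W$ is below any given constant. Then $\beta=\sum_v\beta_v$, since otherwise $G\ge T_u/2\gtrsim W$. Hence $W=\sum_vH_v\approx\sum_vS(N_v)$, with sums over the active children, and both conclusions of Lemma~\ref{lem:gap} apply.

The vector $(V_v)$ is a multiple of $(c_v)$, and $\sum_v\KL(H_v,c_vr)$ is minimized at $r=W$. Thus
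\[ \sum_v\KL(H_v,c_vW)\le\sum_v\KL(H_v,V_v)\lesssim\lambda G,\qquad \sum_v\eta_vH_v\lesssim G. \]
It remains to check that $\hat c_vW\pi_v(z_v)\lesssim\eta_vH_v+\KL(H_v,c_vW)/\lambda$ for light $v$. The third term of $\pi_v$ is covered by~\eqref{eq:kl1}. The second contributes $\eta_vX_v^+\le\eta_vH_v$. For the first, either $H_v\ge c_vW/2$ and we use $\eta\le\eta_v$, or $\KL(H_v,c_vW)\gtrsim c_vW$ and we use $\eta\lesssim1/\lambda$.
\end{proof}

Let $\vartheta$ be a small constant. Each light child keeps an estimate $\hat z_v$. We set $\hat z_v\gets z_v$ at time $0$, at each reset, and whenever $|z_v-\hat z_v|>\vartheta\pi_v(\hat z_v)$. Define its \emph{error} and \emph{share} by
\[ e_v:=2\vartheta\hat c_v\pi_v(\hat z_v),\qquad \phi_v:=c_v+\hat c_v\hat z_v-e_v/2. \]
For the other children let $e_v=\phi_v=0$, and put $\bar e:=\sum_ve_v$. By the Lipschitz bound, $\pi_v(\hat z_v)\le2\pi_v(z_v)$. So for small enough $\vartheta$, when $u$ is active and $v$ is light,
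\begin{equation}\label{eq:share}
\frac{H_v}W-e_v\le\phi_v\le\frac{H_v}W,\qquad \bar e\le\min\Big\{\frac12,\frac GW\Big\},\qquad |\phi_v|+e_v+\hat c_v|\hat z_v|\lesssim c_v+\frac{H_v}W.
\end{equation}

The allocation is computed from the top down, starting from $a_\rt=h$. Given $a_u$, let $\chi:=(\beta-a_u)^+/(1-\bar e)$ and set
\[ a_v:=\begin{cases}\beta_v-\phi_v\chi&\text{if $v$ is light},\\
\min\big\{\beta_v,\ a_u-\sum_{v'\text{ light}}a_{v'}\big\}&\text{if $v$ is active and heavy},\\
0&\text{if $v$ is inactive}.\end{cases} \]

\begin{lemma}[Feasibility]\label{lem:feas}
If $a_u\ge T_u$, then $0\le\chi\le W$, $\ T_v\le a_v\lesssim\beta_v$ for all children $v$, and $\sum_va_v\le a_u$.
\end{lemma}
\begin{proof}
If no child is active, then $\bar e=0$ and $W=\beta$, and the claims are immediate. Otherwise $u$ and its heavy child $v^*$ are active. By~\eqref{eq:share}, $(\beta-a_u)^+\le(W-G)^+\le(1-\bar e)W$, so $\chi\le W$. For light $v$, \eqref{eq:share} then gives $\phi_v\chi\le H_v$ and $|\phi_v|\chi\lesssim\beta_v$, so $T_v\le a_v\lesssim\beta_v$. Let $H_0:=W-\sum_{v\text{ light}}H_v\ge0$. Then
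\[ T_{v^*}+\sum_{v\text{ light}}a_v=\beta-H_0-\chi\sum_{v\text{ light}}\phi_v\le\beta-\chi\Big(\frac{H_0}W+\sum_{v\text{ light}}\frac{H_v}W-\bar e\Big)=\beta-\chi(1-\bar e)\le a_u. \]
Hence $a_{v^*}\ge T_{v^*}$. The remaining claims follow from the definition of $a_{v^*}$.
\end{proof}

Since $T_\rt\le h$, induction shows that $(a_v)$ is an allocation with $a_v\ge T_v$ everywhere. By~\eqref{eq:one}, $a_{r_t}\ge1-10\delta$.

\subsection{Bounding the Movement Cost}

\begin{lemma}\label{lem:move}
Let $R\ge1$ be an upper bound on all the integrals $\int_{Z_v}dz/\pi_v(z)$. Then
\[ \sum_{v\in\ch(u)}\TV(a_v)\lesssim\TV(a_u)+R\,Q_u. \]
\end{lemma}
\begin{proof}
We have $\TV(\beta)\lesssim Q_u$ and $W_t|\Delta c_v|\le\beta_t|\Delta c_v|\le|\Delta\beta_v|+c_v(t-1)|\Delta\beta|$. Since $\Delta(c_vW)=c_v(t-1)\Delta W+W_t\Delta c_v$, Lemmas~\ref{lem:reset} and~\ref{lem:align} give
\begin{equation}\label{eq:coarse}
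\|W\|+\sum_v\|X_v\|+\sum_v\E\sum_tW_t|\Delta c_v|\lesssim Q_u.
\end{equation}

For light $v$, take the potential~\eqref{eq:psi} for the ratio of $X_v$ to $\hat c_vW$, with window $\pi_v$. For other children take the potential $0$. By Lemma~\ref{lem:ratio}, the frozen drift is at most $R|\partial_tX_v|+R\hat c_v|\hat z_v||\partial_tW|$. By~\eqref{eq:share}, $\sum_v\hat c_v|\hat z_v|\lesssim1$. At a reset, the frozen value is at least $-R|X_v(t)|$ and the new value is at most $0$. So the increase is at most $2R\beta_v(t)\lesssim Rj_v(t)$. At any other update the drop is $\Omega(\hat c_vW_t|\Delta\hat z_v|)$. By Lemma~\ref{lem:acct} and~\eqref{eq:coarse}, these drops total $O(RQ_u)$.

Let $W^\circ:=\min\{W_{t-1},W_t\}$. If $v$ is light and is not reset, then $|\Delta\phi_v|+|\Delta e_v|\lesssim|\Delta c_v|+\hat c_v|\Delta\hat z_v|$. If $v$ is reset, we use instead that $(|\phi_v|+e_v)W\lesssim\beta_v$ at both times. Together,
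\begin{equation}\label{eq:fine}
\sum_v\E\sum_tW^\circ\big(|\Delta\phi_v|+|\Delta e_v|\big)\lesssim RQ_u.
\end{equation}
Now apply twice the product rule $|\Delta(FF')|\le\max|F|\cdot|\Delta F'|+\min|F'|\cdot|\Delta F|$, where the maximum and minimum are over the times $t-1$ and $t$. Since $\chi\le W$, $\bar e\le\frac12$ and $\sum_v|\phi_v|\lesssim1$, we get
\[ |\Delta\chi|\lesssim|\Delta a_u|+|\Delta\beta|+W^\circ|\Delta\bar e|,\qquad \sum_v|\Delta(\phi_v\chi)|\lesssim|\Delta\chi|+W^\circ\sum_v|\Delta\phi_v|. \]
With~\eqref{eq:fine}, this bounds the movement of the light children that are not reset. A child that is reset moves by $O(j_v)$, by Lemma~\ref{lem:feas}. A heavy child that is not reset moves by at most $|\Delta\beta_v|+|\Delta a_u|$ plus the movement of its siblings.
\end{proof}

\subsection{Wrapping Up}\label{sec:wrap}

Let $A:=\sum_uw_u\sum_{v\in\ch(u)}\TV(a_v)$ be the expected cost. Multiply Lemma~\ref{lem:move} by $w_u$ and sum over $u$. Since $a_\rt$ is constant, Lemma~\ref{lem:reset} gives $A\le(C/\tau)A+O(R)\cdot\E[\OPT]$ for an absolute constant $C$. We take $\tau\ge\max\{2C,6\}$, so that $A\lesssim R\cdot\E[\OPT]$.

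It remains to bound the integrals. On $[-K,K]$ we have $\pi_v(z)\gtrsim\eta+z^2/\lambda$, which contributes $O(\sqrt{\lambda/\eta})$. For $z\ge1$, substitute $z=e^r$ and use the AM--GM inequality. The contribution is at most
\[ \int_0^{\ell_v+\ln K}\frac{dr}{\eta\ell_v+r/\lambda}\le\int_0^{\ell_v+\ln K}\frac{dr}{2\sqrt{\eta\ell_vr/\lambda}}\lesssim\sqrt{\lambda/\eta}. \]
So we may take $R\approx\sqrt{L\ln(2h)}$.

For a tree of depth $D$, choose instead $\eta:=1/(D+\lambda)$, and $\eta_v:=1/D$ for light $v$. A path contains at most $D$ light nodes, so again $\kappa_v\le5$. The only other properties used above are $\eta\le\eta_v\le1$ and $\eta\lesssim1/\lambda$, and these still hold. Since $Z_v\subseteq[-K,K/\delta]$, the integrals are now
\[ \lesssim\sqrt{\lambda(D+\lambda)}+\int_0^{O(\lambda)}\frac{dr}{1/D+r/\lambda}\lesssim\sqrt{DL}+L\ln(D+1). \]
This completes the proof of Theorem~\ref{thm:dist}. \qed

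\section{A Matching Lower Bound}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. The notation of \S\ref{sec:upper} is no longer in use. By Yao's principle, it suffices to give a random sequence that is hard for deterministic algorithms and can be repeated indefinitely.

Fix integers $m,D\ge1$, and let $M$ be a sufficiently large power of $4$. A node of level $0$ has $m$ leaf children, at distance $1$. A node of level $i\in\{1,\dots,D\}$ has two children of level $i-1$, and so has $n_i:=m2^i$ leaves below it. The edge above a level-$i$ node has length $2\omega_i$, where $\omega_i:=(M/2)^i$. The leaves form an ultrametric, and two leaves below a level-$i$ node are within distance $10\omega_{i-1}$ for $i\ge1$.

A \emph{block} at a level-$0$ node requests each of its leaves once. A block at a level-$i$ node consists of $M$ independent sub-blocks, each at a uniformly random child.

\subsection{The Online Cost}

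\begin{lemma}\label{lem:online}
Suppose a block starts at a level-$i$ node $u$ while the algorithm has $a$ servers below $u$. Its expected cost during the block, on the edges below $u$ and the edge above $u$ (if any), is at least $\omega_i(n_i-a)$.
\end{lemma}
\begin{proof}
For $i=0$, at least $m-a$ leaves must be entered. For $i\ge1$, let $I$ count the times a server enters the subtree of $u$ during the block. Each sub-block starts with at most $a+I$ servers below $u$, and picks its child independently of the past. By induction it costs at least $\omega_{i-1}(n_i-a-\E I)/2$ in expectation. The $M$ sub-blocks thus cost at least $\omega_i(n_i-a-\E I)$, and the edge above $u$ costs at least $2\omega_i\E I$.
\end{proof}

\subsection{The Offline Cost}

The offline problem is a min-cost flow problem~\cite{CKPV}. So a fractional solution of total mass $h$ bounds $\OPT$, up to an additive constant.

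We set one server aside. It waits at the level-$0$ node above the current request. If the requested leaf has mass $1-x$, the spare server lends it mass $x$ and takes it back, at cost $2x$. Let $\rho_i$ bound the distance it travels between level-$0$ nodes within a level-$i$ block. We can take $\rho_0=0$ and $\rho_i=M(\rho_{i-1}+10\omega_{i-1})$. Since $\omega_in_i=M\omega_{i-1}n_{i-1}$, this gives $\rho_i\le20\omega_in_i/m$.

The remaining mass starts and ends each block spread evenly over the leaves of that block, say with mass $1-x$ on each. Let $g_i(x)\,\omega_in_i$ be the least expected cost of such a strategy for a level-$i$ block, counting the loans but not $\rho_i$. Then $g_0(x)\le2x$.

\begin{lemma}[One Level]\label{lem:level}
Let $\varphi\ge g_{i-1}$ on $(0,1)$. Suppose that $\varphi'\ge\sigma>0$ and $\varphi''\le K$ on $[x-d_0,x+d_0]\subset(0,1)$, where $K>0$. Put $\mu=\min\{1,\sigma\}$. If $M\ge(160/\mu)^2$, then
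\[ \varphi(x)-g_i(x)\gtrsim\sigma\mu\min\{d_0,\ \sigma\mu/K\}. \]
\end{lemma}
\begin{proof}
Let $\beta\in(\mu/160,\mu/80]$ be a power of $\frac12$, and let $d=\min\{d_0,\beta\sigma/(4K)\}$. Divide the $M$ sub-blocks into groups of $\beta^{-2}$ consecutive ones. In each group, the child chosen more often receives an expected fraction at least $\frac12+\frac\beta4$ of the sub-blocks, by Khintchine's inequality. Before the group, move mass $d$ per leaf to that child from its sibling, and afterwards move it back. This costs at most $20d\,n_{i-1}\omega_{i-1}$ per group. Therefore
\begin{align*}
g_i(x)&\le\frac{\varphi(x-d)+\varphi(x+d)}2-\frac\beta4\big(\varphi(x+d)-\varphi(x-d)\big)+20d\beta^2\\
&\le\varphi(x)+\frac{Kd^2}2-\frac{\beta\sigma d}2+20d\beta^2\ \le\ \varphi(x)-\frac{\beta\sigma d}8.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:offline}
For $x\in(0,1)$, write $y=1-x$ and $t=1+\ln(1/x)$. If $M$ is large enough in terms of $D$, then
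\[ g_D(x)\lesssim\frac x{yD}+\frac x{\sqrt{Dt}}. \]
\end{lemma}
\begin{proof}
We show by induction that $g_i\le\varphi_{j_0+i}$, where
\[ \varphi_j(x):=A\Big(\frac x{yj}+\frac{1-\sqrt y}{\sqrt{jt}}\Big). \]
Here $j_0$ and then $A\ge2j_0$ are large constants, on which the implicit constants in the induction do not depend. The base case holds since $\varphi_{j_0}(x)\ge2x$. Since $\varphi_j-\varphi_{j+1}\le\varphi_j/j$, it suffices to show that Lemma~\ref{lem:level}, applied to $\varphi=\varphi_j$, gains at least $\varphi(x)/j$. In both cases below $\sigma\gtrsim1/j$, so one value of $M$ works for all levels and all $x$.

\emph{Case 1: $x\le\frac12$.} Take $d_0=x/2$. Write $\varphi=x\psi$, where
\[ \psi=A\Big(\frac1{yj}+\frac1{(1+\sqrt y)\sqrt{jt}}\Big)\approx A\Big(\frac1j+\frac1{\sqrt{jt}}\Big). \]
The function $\psi$ is increasing. On $(0,\frac34]$ it satisfies $x\psi'+x^2|\psi''|\lesssim\psi/t$, because $x\le1/t$. So we can take $\sigma\approx\psi(x)$ and $K\approx\psi(x)/(xt)$, and the gain is $\gtrsim\varphi\cdot\min\{\mu,\mu^2t\}$. If $\mu=1$, this is $\Omega(\varphi)$, which suffices for $j\ge j_0$. Otherwise $\mu\gtrsim A/j$ and $\mu^2t\gtrsim A^2/j$, which suffices for large $A$.

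\emph{Case 2: $x>\frac12$.} Take $d_0=y/2$. On $[\frac14,1)$, the function $t^{-1/2}$ is increasing, is $\approx1$, and has bounded first and second derivatives. Hence $\varphi\approx A(\frac1{yj}+\frac1{\sqrt j})$, and we can take
\[ \sigma\approx A\Big(\frac1{y^2j}+\frac1{\sqrt{yj}}\Big)\gtrsim\varphi,\qquad K\approx\frac\sigma y. \]
The gain is $\gtrsim\sigma\mu^2y$. If $\mu=1$, use $\frac1{yj}+\sqrt{y/j}\ge j^{-2/3}$ to get $\sigma y\gtrsim j^{-1/6}\varphi$, which suffices for $j\ge j_0$. Otherwise $\mu^2y\gtrsim A^2/j$, so the gain is $\gtrsim A^2\varphi/j$, which suffices for large $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

For bounded $h$ the claim is a ratio of $\Omega(1)$, which follows from uniformly random requests on a uniform metric with $2k$ points. So let $h$ be large, and set $D:=\lfloor\frac14\log_2h\rfloor$. Then $L\lesssim D$. We write $n=n_D$, which can be any multiple of $2^D$. The offline solution uses $x=1-(h-1)/n$.

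\emph{Case 1: $k\le2h$.} Let $s:=k-h+1$. We may assume $s\ge\sqrt h$. Otherwise, increase $k$ to $h-1+\lceil\sqrt h\,\rceil$; this only helps the algorithm, and changes $L$ by at most a constant factor. Choose $n\in[k+s,k+2s]$, and repeatedly issue blocks at the root. Then $xn\approx s$, $y\approx1$ and $t\approx L$. By Lemma~\ref{lem:online}, each block costs the algorithm at least $\omega_Ds$ in expectation. By Lemma~\ref{lem:offline} and the bound on $\rho_D$, the expected offline cost per block is
\[ \lesssim\omega_D\Big(\frac s{\sqrt{DL}}+2^D\Big)\lesssim\frac{\omega_Ds}{\sqrt{DL}}. \]
The last step uses $2^D\le h^{1/4}$ and $s\ge\sqrt h$. The ratio is $\Omega(\sqrt{DL})$.

\emph{Case 2: $k>2h$.} Now $L\approx1$. Choose $n\in[h\sqrt D,2h\sqrt D]$, and attach $2k$ copies of the tree to a new root by edges of length $2\omega_D$. Repeatedly issue a block at a uniformly random copy. That copy holds at most $\frac12$ online servers in expectation, so the block costs the algorithm at least $\omega_Dn/2$. The offline solution moves all its mass to the copy, at cost $O(\omega_Dh)$. Since $y\approx1/\sqrt D$, serving the block costs it $O(\omega_D(n/\sqrt D+2^D))$. Both terms are $O(\omega_Dn/\sqrt D)$, so the ratio is $\Omega(\sqrt D)$. \qed

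\appendix

\section{Proofs from Section~\ref{sec:upper}}\label{sec:app}

\subsection{Two Estimates for Plans}

Write $\Phi(s,y):=\sqrt{s(s+y)}-s$ for the second term of $f^\kappa$. It satisfies
\begin{equation}\label{eq:phi}
\sqrt{sy}-s\le\Phi(s,y)\le\sqrt{sy},\qquad |\Phi(s,y)-\Phi(s',y)|\le|\sqrt s-\sqrt{s'}|\sqrt y.
\end{equation}
The second bound holds because $0\le\partial\Phi/\partial s\le\frac12\sqrt{y/s}$.

\begin{lemma}\label{lem:two}
Let $\xi=(b,s,y,x)$ be a plan for $N$, and let $s':=4s+10^{-4}U(y)$. For every $z\ge0$,
\begin{align}
\val^\kappa(b,s',y,x)-\val^\kappa(\xi)&\ge(s'-s)+10^{-3}U(y)-56s,\label{eq:a}\\
\val^\kappa(\xi)&\le z+9\,U((N-z)^+)-\tfrac18\big(\spr(\xi)+|b-z|\big).\label{eq:b}
\end{align}
\end{lemma}
\begin{proof}
Let $U=U(y)$. By~\eqref{eq:phi}, replacing $s$ by $s'$ raises $\E\Phi$ by at least
\[ \sqrt{s'U}-s'-\sqrt{sU}\ge\tfrac12\sqrt{s'U}-s'\ge U/200-s'. \]
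By~\eqref{eq:gamma}, it raises the two $\Gamma$ terms by at most $12s'$ in total. So the left side of~\eqref{eq:a} exceeds $s'-s$ by at least $U/200-14s'\ge10^{-3}U-56s$.

For~\eqref{eq:b}, let $y_0=(N-z)^+$ and $r=|b-z|$. Since $y\le y_0+x+(z-b)^+$ and $\Phi$ is $\frac12$-Lipschitz in $y$, the bounds~\eqref{eq:gamma} and~\eqref{eq:phi} give
\[ f^\kappa(\xi)\le b+\tfrac12(z-b)^++\sqrt{sy_0}-4s-\tfrac32x. \]
If $b>z$, then $x\ge(r-y_0)^+\ge r-\sqrt{ry_0}$. So whether or not $b>z$,
\[ f^\kappa(\xi)\le z-\tfrac14r-\tfrac14x-4s+2\sqrt{ry_0}+\sqrt{sy_0}. \]
Take expectations, and use $2\sqrt{rU(y_0)}\le r/8+8U(y_0)$ and $\sqrt{sU(y_0)}\le s+U(y_0)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:spread}}

Write $T=T^\kappa(N)$ and $S=S(N)$, and let $z^*$ attain the minimum that defines $S$. By~\eqref{eq:gamma},
\begin{equation}\label{eq:zstar}
\E\,g^\kappa(z^*,\delta z^*;N)\ge z^*-10S.
\end{equation}
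Together with~\eqref{eq:b} for $z=z^*$, this gives, for every plan,
\begin{equation}\label{eq:near}
|T-z^*|\lesssim S,\qquad \spr(\xi)+|b-z^*|\lesssim S+\dft(\xi).
\end{equation}

(i) The first bound is in~\eqref{eq:near}. The third follows from~\eqref{eq:a}, whose left side is at most $\dft(\xi)$. Apply the third bound to the plan $(b,s,(N-b)^+,(b-N)^+)$, whose deficit is at most $\dft(\xi)$. We get
\[ S\le\delta b+\E(b-N)^++U((N-b)^+)\lesssim\spr(\xi)+\dft(\xi). \]

(ii) The zero plan has spread $0$ and deficit $T$, so $S\lesssim T$ by~(i). By~\eqref{eq:near}, $T^3(N)-T\lesssim S\lesssim T$. For an optimal plan, \eqref{eq:near} gives $n\lesssim T+S\lesssim T$, while $T\le b+\sqrt{sU(y)}\lesssim n$ by~(i). Finally, $S\gtrsim s\ge\delta n/2\gtrsim\delta T$.

(iii) We have just shown the upper bound. For the lower bound, evaluate an optimal plan for $\kappa$ with parameter $3$. Its value rises by at least $\spr(\xi)\approx S$.

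(iv) An optimal plan for $N'$ has spread $\approx S(N')$, and is a plan for $N$ with deficit $d$. Apply~(i). \qed

\subsection{Proof of Lemma~\ref{lem:gap}}

Let $\xi_v$ be an optimal plan for $N_v$ with parameter $\kappa_v$, with $y_v=(N_v-b_v)^+$ and $x_v=(b_v-N_v)^+$. Since $T_v>0$, both $n_v$ and $s_v$ are positive. The sum $\xi=(b,s,y,x)$ of these plans is a plan for $N$, and $y\le N$. Put
\[ \eta_v=\kappa_v-\kappa,\qquad \rho_v=n_v/n,\qquad S_v=\E p_v\approx S(N_v),\qquad S=\sum_vS_v=\spr(\xi). \]
Expanding the definition of $f^\kappa$ gives
\begin{multline}\label{eq:identity}
G\ge\val^\kappa(\xi)-\sum_vT_v=\sum_v\Big[\eta_v(s_v+S_v)+\frac{\KL(s_v,\rho_vs)+\E\,\KL(p_v,\rho_vp)}\lambda\\
+\frac12\E\Big(\sqrt{sq}\,\big(\sqrt{s_v/s}-\sqrt{q_v/q}\big)^2\Big)\Big].
\end{multline}
All terms are nonnegative. This proves the first claim, and shows that $\dft(\xi)\le G$.

Now assume the remaining hypotheses. For small $c$, Lemma~\ref{lem:spread} gives $S(N)\approx S$, $U(y)\lesssim s+G$, and $T\approx\sum_vT_v\approx n$. Hence $H_v\approx S_v$ and $V_v\approx\rho_vS$. Let $I_v$ be $\rho_vG$ plus $\lambda$ times the $v$-th summand in~\eqref{eq:identity}, so that $\sum_vI_v\lesssim\lambda G$. Also let
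\[ A_v:=\E\big|\sqrt{s_vq_v}-\rho_v\sqrt{sq}\big|+\big|\sqrt{s_v}-\sqrt{\rho_vs}\big|\;\E\sqrt{\rho_vy}. \]
If $s\le G$, then Cauchy--Schwarz gives $\sum_vA_v\le2\E\sqrt{sq}+2\sqrt{sU(y)}\lesssim G$. In that case we add $A_v$ to $I_v$, which preserves the bound on $\sum_vI_v$.

It suffices to prove that $\KL(H_v,V_v)\lesssim I_v$. Fix $v$, and write $\rho=\rho_v$ and $I^*=I_v+\sqrt{I_v\rho S}$. Let $e:=|s_v-\rho s|$, which equals $|b_v-\rho b|$ because $n_v=\rho n$.

\emph{Step 1: the plan $\xi_v$ is close to $\rho\xi$.} We claim that
\begin{equation}\label{eq:close}
e+\E|p_v-\rho p|+A_v\lesssim I^*.
\end{equation}
For the first two terms this follows from~\eqref{eq:kl2} and Cauchy--Schwarz. For $A_v$ we may assume $s>G$, so that $U(y)\lesssim s$ and $\E\sqrt{sq}\lesssim s$. The second part of $A_v$ is then $\lesssim\sqrt{I_v\rho s}$ by~\eqref{eq:kl1}. For the first part, put $\alpha=s_v/s$ and $\gamma=q_v/q$. Then
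\[ \sqrt{s_vq_v}-\rho\sqrt{sq}=\sqrt{sq}\,\big(\sqrt\alpha(\sqrt\gamma-\sqrt\alpha)+(\alpha-\rho)\big). \]
By Cauchy--Schwarz, its expected absolute value is $\lesssim\sqrt{s_vI_v}+e$. This is $\lesssim I^*$ because $s_v\le\rho s+e$.

\emph{Step 2: the misfit of $\rho$ is small.} Let $g=g^{\kappa_v}(b_v,s_v;\cdot)$, $F=f^{\kappa_v}(\xi_v)=g(N_v)$, and $F'=\rho f^{\kappa_v}(\xi)$. By~\eqref{eq:gamma} and~\eqref{eq:close}, $\E|F-F'|\lesssim I^*$.

The tuple $(b_v,s_v,\rho y,\min\{b_v,\rho x+e\})$ is a plan for $\rho N$. Comparing it with $\rho\xi$ by means of~\eqref{eq:gamma} and~\eqref{eq:phi}, we get
\[ g(\rho N)\ge F'-O(e)-|\sqrt{s_v}-\sqrt{\rho s}|\sqrt{\rho y}. \]
Since $g$ is nondecreasing,
\[ 2\,T^{\kappa_v}(\min\{N_v,\rho N\})\ge2\,\E\min\{g(N_v),g(\rho N)\}\ge\E F+\E F'-O(I^*). \]
Here $\E F=T_v$ and $\E F'\ge\rho(T-G-2\eta_vS)$. Also $\eta_v\rho S\le\eta_vS_v+\E|p_v-\rho p|\lesssim I^*$. Therefore $M_v(\rho)\lesssim I^*$, and so $|H_v-V_v|\lesssim I^*$.

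\emph{Step 3: conclusion.} If $S_v\le4\rho S$, then $H_v\lesssim V_v$. Hence $|H_v-V_v|\lesssim\min\{V_v,I^*\}\lesssim\sqrt{I_vV_v}$, and~\eqref{eq:kl1} gives $\KL(H_v,V_v)\lesssim I_v$. If $S_v>4\rho S$, then
\[ \KL(H_v,V_v)\lesssim S_v\ln\frac{S_v}{\rho S}\lesssim\KL(S_v,\rho S)\le\E\,\KL(p_v,\rho p)\le I_v, \]
where the third inequality is Jensen's. \qed

\subsection{Proof of Lemma~\ref{lem:base}}

For a pair $\theta=(b,s)$ with $s\ge\delta b\ge0$, let $\Psi_t(\theta):=-\E[g^3(\theta;N_v(t))\mid\F_t]$. Let $\theta_0$ minimize $\Psi_0$, and for $t\ge1$ let $\theta_t$ minimize $\Psi_t(\theta)+\frac1{16}\|\theta-\theta_{t-1}\|_1$. These minimizers exist by~\eqref{eq:b}. At the root, $N_\rt=h$ is constant, so $\theta_t$ never moves. By the triangle inequality,
\begin{equation}\label{eq:lazy}
\Psi_t(\theta_t)-\Psi_t(\theta)\le\tfrac1{16}\|\theta-\theta_t\|_1\qquad\text{for all }\theta.
\end{equation}
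Write $\theta_t=(b,s)$, and let $z^*$ attain $S(N_v)$. Take $\theta=(z^*,\delta z^*)$ in~\eqref{eq:lazy}. With~\eqref{eq:zstar} and~\eqref{eq:b}, this gives
\[ \tfrac18\big(s+|b-z^*|\big)\le19S(N_v)+\tfrac1{16}\big(|b-z^*|+s+\delta z^*\big), \]
so $s+|b-z^*|\lesssim S(N_v)$. Next take $\theta=(b,s')$ as in~\eqref{eq:a}, which gives $U((N_v-b)^+)\lesssim s$. By~\eqref{eq:b} with $z=b$, we conclude that $T^3(N_v)\le b+K_1s$ for an absolute constant $K_1$.

Define $B_v:=b+K_1s$. Then $0\le B_v-T^3(N_v)\lesssim S(N_v)$ by~\eqref{eq:near}. In particular $\theta_t$ and $\Psi_t(\theta_t)$ are bounded. The frozen drift of $\Psi$ is at most $6\mu_v$, and each update gives a drop of at least $\|\theta_t-\theta_{t-1}\|_1/16$. Lemma~\ref{lem:acct} gives $\TV(B_v)\lesssim m_v$. \qed

\end{document}
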